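# Generators and relations of canonical rings of algebraic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the canonical ring of a minimal complex surface of general type with $p_g\ge 4$ and arbitrary irregularity. We prove that:

a) the ring is generated in degrees $\le 4$, with relations in degrees $\le 8$;

b) it is generated in degrees $\le 3$ if and only if the bicanonical map embeds the base scheme of the canonical system, and the relations then have degrees $\le 6$;

c) this happens whenever all canonical curves are 3-connected, which settles the irregular case of a conjecture of Ciliberto for $p_g\ge4$.

## Introduction

Many classification results for surfaces of general type are obtained by writing down the canonical ring $R=\bigoplus_m H^0(S,mK_S)$. For this one has to know in which degrees its generators and relations lie. For curves of genus at least 2, the degrees are at most 3 and 6 respectively. For surfaces the problem was taken up by Green [G1] when $|K_S|$ is free, and by Ciliberto [Ci] in general (see [ML] for $p_g=0$).

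Ciliberto gave examples of surfaces whose canonical curves are not 3-connected and whose rings are not generated in degrees $\le 3$. He conjectured that 3-connectedness implies generation in degrees $\le3$, at least if $q=0$ ([Ci], §4; see the account in [Fr]).

The regular case is well understood. Reid [R] obtained the bounds 3 and 6 when there is an irreducible canonical curve, apart from small invariants. Konno [K2] refined the results of Ciliberto and Reid, assuming that the fixed part of $|K_S|$ contains no Francia cycle. Franciosi [Fr] proved generation in degrees $\le 3$ when $q=0$ and some canonical curve is 3-connected and not honestly hyperelliptic. For irregular surfaces, the best general bounds known to us are 5 for generators and 10 for relations ([Ci], [K2]).

We prove a result with no hypothesis on the irregularity or on the canonical system. Let $X$ be the canonical model of $S$, let $Y\subset X$ be the base scheme of $|K_X|$, and consider the condition

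$(*)$ *the bicanonical morphism restricts to a closed embedding of $Y$.*

**Theorem 0.1.** *Let $S$ be a minimal surface of general type with $p_g\ge4$. Then $R$ is generated in degrees $\le4$, with relations in degrees $\le 8$. Moreover, the following are equivalent:*

1. *$R$ is generated in degrees $\le3$;*
2. *$R$ is generated in degrees $\le3$, with relations in degrees $\le6$;*
3. *condition $(*)$ holds.*

**Corollary 0.2.** *If $p_g\ge4$ and every curve in $|K_S|$ is numerically 3-connected, then $R$ is generated in degrees $\le3$, with relations in degrees $\le 6$.*

By the Miyaoka–Yau inequality, the hypothesis $p_g\ge4$ omits only finitely many families, all with $K^2\le36$. It is sharp for the equivalence and for the corollary (Remark 5.10). For irregular surfaces, "every curve" cannot be replaced by "some curve" (Example 5.9).

On a regular surface, a multiplication map can be studied by restricting it to a curve in the linear system of one factor; see [Ci], and [GP], Observation 2.3, where this is combined with Butler's theorems on curves. On an irregular surface the restriction loses information. We measure the loss by a Massey product with values in $H^1(\mathcal O_X)$. A symmetry argument shows that this product vanishes unless $q\le2$ or $X$ fibers over a curve of genus $\ge2$. For $q\le 2$ we choose the canonical curve according to the product. For fibered surfaces we use semistability on the base curve.

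Our treatment of non-reduced curves follows [CFHR], [K1] and [Fr] in reducing to numerical conditions on subcurves.

**Convention.** We work over $\mathbb C$ and always assume $p_g\ge4$. We write $\pi:S\to X$, $K=K_X$, $V=R_1$ and $W=R_2$. The divisorial part of $Y$ is $Z$. The letters $x,y$ denote sections of $K$, and $r,s$ denote sections of $2K$. The restriction of a space of sections $U$ to a subscheme $A$ is $U_A$. Cochains are Čech cochains for a fixed affine cover, with differential $\delta$.

Recall that $H^1(mK)=0$ for $m\neq0,1$, that $|2K|$ is free ([Ca], Theorem 1.11), and that $4K$ is very ample [Bo]. Other standard facts on surfaces can be found in [BHPV].

## 1. Curves on the canonical model

In this section we translate $(*)$ into numerical information on canonical curves.

A *curve* is a nonzero effective Weil divisor $A$ on $X$, viewed as a subscheme. Its dualizing sheaf is $\omega_A=\mathcal O_X(K+A)/\mathcal O_X(K)$. Thus $\omega_A\subset\omega_D$ for $A\le D$. If $D$ is Cartier, this subsheaf consists of the sections vanishing on $D-A$. Put
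$$\nu(A)=KA+\chi(\mathcal O_A),\qquad \tau(A)=KA-h^1(\mathcal O_A)=\nu(A)-h^0(\mathcal O_A),$$
$$j(A)=\dim\ker\big(H^1(\mathcal O_X)\to H^1(\mathcal O_A)\big).$$

The *support* of a nonzero family of sections of $\omega_D(-mK)$ is the least $A\le D$ such that they lie in $\omega_A(-mK)$. A single section with support $A$ gives an injection
$$\mathcal O_A(mK)\hookrightarrow\omega_A\quad\text{with cokernel of length }(2-m)KA-2\nu(A).\tag{1.1}$$

Let $\mathcal O_S(-\hat A)$ be the divisorial part of $I_A\mathcal O_S$. The singularities of $X$ are rational, so $R\pi_*\mathcal O_S(-\hat A)=I_A$. Hence
$$2\nu(A)=\hat A(K_S-\hat A).$$
If $A\le D$ with $D$ Cartier, then $\hat A\le\pi^*D$.

Let $V_0\subset V$ have dimension $\ge2$, and let $G$ be a moving component of a general member of $|V_0|$. Then $G$ is not rational. For a curve $A'\ge G$ we have $j(A')=0$, unless $|V_0|$ is composed with an irrational pencil and $A'$ lies in its fibers. In that case $j(A')$ is at most the genus of the base.

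If $|K|$ is composed with a pencil, its general member is $Z+F_1+\dots+F_n$. By [X1], either the pencil is rational, $q\le2$ and $n=p_g-1$, or it is elliptic, $q=1$ and $n=p_g$.

**Proposition 1.2.** *Assume $(*)$, and let $C\in|K|$ be general. Then $\nu(A)\ge2$ and $\tau(A)\ge1$ for all $0<A<C$. If $|K|$ is composed with a pencil, then $KF_i\ge4$. For an elliptic pencil, it suffices that the $F_i$ be distinct smooth fibers not contained in $Z$.*

The proof rests on three lemmas. For estimates similar to the first, see [KM].

**Lemma 1.3.** *Let $h\in H^0(\mathcal O_A)$ be neither zero nor a unit. Let $A_1$ be the curve defined by its annihilator, and let $A_2=A-A_1$. Then $A_2\neq0$, and*
$$\nu(A)\ge\nu(A_1)+\nu(A_2),\qquad \tau(A)\ge\tau(A_1)+\tau(A_2).$$
*Consequently, if $\nu\ge k\ge1$ on all subcurves of $A$, then $\tau(A)\ge k-1$.*

*Proof.* The section $h$ is a zero divisor of the Artinian ring $H^0(\mathcal O_A)$, so $A_2\ne0$. We have $h\mathcal O_A\cong\mathcal O_{A_1}$, and $\mathcal O_A/h\to\mathcal O_{A_2}$ is onto with kernel of finite length. Both inequalities follow. The last assertion is clear if $h^0(\mathcal O_A)=1$, and follows by induction otherwise. $\square$

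**Lemma 1.4.** *Let $C=A+A'\in|K|$ with $A,A'\ne0$. Then:*

(a) *$\nu(A)=\nu(A')\ge1$ and $\tau(A)\ge0$.*

(b) *$(KA)(KA')\le2\nu(A)K^2$. In particular, if $\nu(A)=1$ and $K^2\ge10$, then $KA\le2$ or $KA'\le2$.*

(c) *$\dim W_A=KA+1+\tau(A')-j(A')=h^0(\omega_A)+1+\tau(A)+\tau(A')-j(A')$.*

*Proof.* The equality in (a) comes from $0\to\omega_{A'}\to\omega_C\to\mathcal O_A(2K)\to0$. The inequalities follow from the numerical connectedness of $\pi^*C$ and Lemma 1.3. Part (b) is the Hodge index theorem for $\hat A$.

For (c), the kernel of $W\to W_A$ is $H^0(K+A')$. By adjunction it has dimension $p_g+h^1(\mathcal O_{A'})-q+j(A')$, whereas $\dim W=K^2+1+p_g-q$. $\square$

A *Francia curve* is a curve $A$ with $KA\le2$ and $\nu(A)=1$, that is, with $p_a(A)=KA\le 2$. Its proper subcurves have degree 1, so they have $\nu\ge1$ by the index theorem. Hence $h^0(\mathcal O_A)=1$ by Lemma 1.3.

**Lemma 1.5.** *Assume $(*)$. Then $Z$ contains no Francia curve. Every integral component $\Gamma$ of $Z$ has $\dim W_\Gamma\ge3$, with equality only if $\Gamma\cong\mathbb P^1$ and $K\Gamma=1$.*

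*Proof.* A Francia curve has $H^1(\mathcal O_A(2K))=0$ by (1.1), so $h^0(\mathcal O_A(2K))=KA+1$. If $2K$ embedded it, the image would be a curve of degree 2 in $\mathbb P^1$ or a plane quartic of arithmetic genus 2. Neither exists.

The image of $\Gamma$ has even degree $2k$, where $k=K\Gamma$, so it is not a line. If it is planar, then $(2k-1)(k-1)=p_a(\Gamma)\le k$, so $k=1$. $\square$

(1.6) *Proof of Proposition 1.2.* Let $G\ne C$ be a moving component and put $\xi=G\cap(C-G)$. Then $\xi\subset Y$. Indeed, $\xi=G\cap Z$ except in the case of a rational pencil, and in that case $V_G$ is spanned by a section vanishing on $C-G$.

The sequence
$$0\to\omega_G\to\mathcal O_G(2K)\to\mathcal O_\xi\to0$$
shows that $\xi$ has length $2\nu(G)$. It also shows that $\xi$ imposes dependent conditions on $2K$, since $H^1(\mathcal O_G(2K))=0$ by (1.1). So $(*)$ forces $\nu(G)\ge2$. The strict transform $\tilde G\subset S$ has $\tilde G^2\ge0$ and $p_a(\tilde G)\le p_a(G)$. Therefore $KG\ge2\nu(G)\ge4$.

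Suppose that $C=A+A'$ with $\nu(A)=1$. In the pencil case $K^2\ge12$. Then $A$ or $A'$ has degree $\le2$ and is a Francia curve in $Z$, contrary to Lemma 1.5.

Otherwise $C=Z+G$. We may assume $A\le Z$, and then $k=KA\ge3$. Since surfaces of degree $\le3$ are ruled, $\tilde G^2\ge4$. With $k'=KA'$ we get
$$k'^2\ge(KG)^2\ge4K^2\ge4(k'+3),$$
so $k'\ge6$. Lemma 1.4(b) gives $(k-2)(k'-2)\le4$. Hence $k'=KG=6$ and $A'=G$, contradicting $\nu(G)\ge2$.

The bound on $\tau$ follows from Lemma 1.3. $\square$

## 2. Koszul cocycles on curves

This section contains two variants of Green's $H^0$-lemma for possibly non-reduced curves; compare [K1], §1 and [Fr], §2.

The first is deduced from Green's linear syzygy theorem ([G2]; [E], Theorem 7.1). It states the following. Let $N=\bigoplus_{i\ge0}N_i$ be a finitely generated graded $\operatorname{Sym}U$-module. If the Koszul map $\bigwedge^pU\otimes N_0\to\bigwedge^{p-1}U\otimes N_1$ is not injective, then
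$$p\le\max\big(\dim N_0-1,\ \dim\{(s,\langle\sigma\rangle): s\in U,\ 0\ne\sigma\in N_0,\ s\sigma=0\}\big).$$

**Lemma 2.1.** *Let $U\subset W$, and let $\beta:\bigwedge^kU\to H^0(\omega_D(-mK))$ be a nonzero Koszul cocycle, meaning that $\sum(-1)^is_i\beta(s_0,\dots,\hat s_i,\dots,s_k)=0$. Then some section of $\omega_D(-mK)$ has a support $A$ with*
$$\dim U_A\le h^0(\omega_A(-mK))+k-1.$$

*Proof.* Apply the theorem, with $p=\dim U-k$, to the module generated by $N_0=H^0(\omega_D(-mK))$. The pairs in which $\sigma$ has support $A$ form a set of dimension $\dim U-\dim U_A+h^0(\omega_A(-mK))-1$. There are finitely many $A$, and for the support of a general $\sigma$ this number is at least $\dim N_0-1$. $\square$

The second variant keeps track of multiplication by $V$ as well.

(2.2) *Construction.* Let $D$ be a Cartier curve, and let $U$ be a subspace of $W$ or of $H^0(\mathcal O_D(2K))$. Let $\alpha$ be a 1-cocycle of $\omega_D(-4K)$ that is not a coboundary. Suppose that
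$$s\alpha=\delta c_s\quad(s\in U),\qquad y\alpha=\delta c_y\quad(y\in V),\qquad y'c_y=yc_{y'},$$
with $c_s$ and $c_y$ depending linearly on their subscripts. Define
$$\beta(s,s')=sc_{s'}-s'c_s\in H^0(\omega_D),\qquad\gamma(s,y)=yc_s-sc_y\in H^0(\omega_D(-K)).$$
Then $\beta$ is a Koszul cocycle, and
$$y\beta(s,s')=s\gamma(s',y)-s'\gamma(s,y),\qquad y'\gamma(s,y)=y\gamma(s,y').\tag{2.2.1}$$

Suppose that $U$ has no base points and that $\beta$ vanishes on $A'\le D$. Then on $A'$ we have $c_s=su$ for a 0-cochain $u$ with $\delta u=\alpha$. Hence
$$\gamma(s,y)|_{A'}=s\kappa_y,\quad\text{where }\kappa_y=yu-c_y\text{ is a global section on }A'.\tag{2.2.2}$$
Taking $A'=D$, we see that $\beta\ne0$ whenever $U$ has no base points.

**Definition 2.3.** Let $A\le D$ and assume $U_A\supset W_A$. A *pair on $A$* consists of a Koszul cocycle $\beta:\bigwedge^2U\to H^0(\omega_A)$ with support $A$, together with a map $\gamma:U\otimes V\to H^0(\omega_A(-K))$ satisfying (2.2.1).

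**Lemma 2.4.** (a) *If a curve carries a pair, so does some subcurve $A$ with $h^0(\mathcal O_A)=1$ and $\dim U_A\le h^0(\omega_A)+1$.*

(b) *Under $(*)$, no Francia curve carries a pair.*

*Proof.* (a) Take $A$ minimal among the subcurves carrying a pair. For $h$ as in Lemma 1.3, $(h\beta,h\gamma)$ would be a pair on $A_1$. So $h^0(\mathcal O_A)=1$.

Outside a finite subset of $A$, the surface is smooth and $\beta$ generates $\omega_A$. At such a point $p$, the skew form $\beta_p$ on $U$ is nonzero and satisfies $\mathrm{ev}_p\wedge\beta_p=0$. Its radical therefore has codimension 2. A general $s\in U$ lies in none of these radicals, and its zero scheme on $A$ is finite and consists of such points.

If $\beta(s,s')=0$, then $s'\beta(s,r)=s\beta(s',r)$ for all $r$. At each zero of $s$, some $\beta(s,r)$ generates $\omega_A$. So $s'/s$ is regular on $A$, hence constant. It follows that $\dim U_A-1\le h^0(\omega_A)$.

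(b) By Lemma 1.5, some $y$ is nonzero on $A$. Then $y\beta\ne0$, so $\gamma(\cdot,y)\ne0$. By (1.1), every nonzero section of $\omega_A(-K)$ trivializes this sheaf. We may therefore regard $\gamma$ as scalar valued.

Now (2.2.1) shows that $V_A=\mathbb Cy$, and that every $s$ in the hyperplane $\ker\gamma(\cdot,y)$ is divisible by $y$ on $A$. So the zero scheme of $y$ on $A$ lies in $Y$, and the bicanonical morphism contracts it to a reduced point. It is thus finite, of length $KA$, and $KA=2$ by (1.1). This contradicts $(*)$. $\square$

## 3. Generators and relations of high degree

Here we prove the bounds that do not involve the structure of $R_4$. Let $P=\operatorname{Sym}(V\oplus W)$, with $V$ in degree 1 and $W$ in degree 2.

**Theorem 3.1.** *We have $\operatorname{Tor}^P_0(R,\mathbb C)_m=0$ for $m\ge5$, and $\operatorname{Tor}^P_1(R,\mathbb C)_m=0$ for $m\ge8$. Under $(*)$, the latter group also vanishes for $m=7$.*

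*Proof.* Let $i\in\{0,1\}$ and $m\ge2i+5$. Consider
$$\mathcal K^{k,l}=\operatorname{Hom}\Big(\textstyle\bigwedge^kV\otimes\bigwedge^lW,\ \mathcal O_X((1-m+k+2l)K)\Big),$$
with Koszul differentials $d'$ for $V$ and $d''$ for $W$. The total complex $(\mathcal K^\bullet,d)$ is exact because $W$ has no base points. So the spectral sequence $E_2^{a,b}=H^a(H^b(\mathcal K^\bullet))$ converges to zero. By Serre duality, $E_2^{i,2}$ is dual to $\operatorname{Tor}_i^P(R,\mathbb C)_m$.

First we show that $E_2^{i+3,0}=0$. It suffices to prove $d'$-exactness on global sections when $k+l=i+3$. The twist there is at most $2-k$, so only $k\le2$ matters.

- For $k=0$, the map $d'$ is injective.
- For $k=1$, a map $\varepsilon$ from $V$ to $R_0$ or $R_1$ with $y\varepsilon(x)=x\varepsilon(y)$ is, respectively, zero or a scalar.
- For $k=2$, a cocycle $\bigwedge^2V\to\mathbb C$ is zero because $\dim V\ge3$.

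Therefore $d_2:E_2^{i,2}\to E_2^{i+2,1}$ is injective.

When $k+l=i+2$ the twist is $2i+5-m-k$. Hence $H^1(\mathcal K^{k,l})=0$ unless $m=2i+5$ and $k=0$. This settles the case $m>2i+5$.

Now let $m=2i+5$. Represent a class of $E_2^{i,2}$ by a 2-cocycle $\Phi$, and write $d\Phi=\delta\Psi$. Then $\theta=d\Psi$ represents $d_2\Phi$, and $d\theta=0$. Index components by $k$. We can write $\theta=\theta_0+\delta c$ with $c_0=0$. Put $\varepsilon=dc$, so that
$$\varepsilon_0=0,\qquad d\varepsilon=0,\qquad\delta\varepsilon=-d\theta_0 .$$

For $k\ge2$ the component $\varepsilon_k$ is a global section of twist $2-k$. It vanishes for $k\ge3$. Then $d'\varepsilon_2=0$, so $\varepsilon_2=0$. In turn $d'\varepsilon_1=0$, so $\varepsilon_1=d'h$ for a 0-cochain $h$ of maps from $\bigwedge^{i+2}W$ to rational functions. Since $Vh$ is regular, $h$ takes values in $\mathcal O_X(Z)$. The remaining equations give $d''h=0$ and $\delta h=-\theta_0$.

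Thus $h$ induces a Koszul cocycle
$$\beta:\textstyle\bigwedge^{i+2}W\to H^0(\mathcal O_X(Z)/\mathcal O_X)=H^0(\omega_Z(-K)).$$
If $\beta=0$, then $\theta_0$ is a coboundary and we are done.

Otherwise Lemma 2.1 gives a curve $A\le Z$, the support of a section of $\omega_Z(-K)$, with
$$\dim W_A-h^0(\omega_A(-K))\le i+1.$$
By duality, Riemann–Roch and (1.1),
$$h^0(\omega_A(-K))=h^0(\mathcal O_A(K))-\nu(A)\le h^0(\omega_A)-\nu(A).$$
Write a general canonical curve as $A+A'$. Lemma 1.4(c) now yields $\nu(A)\le i+j(A')$.

If $j(A')\ne0$, the canonical pencil is elliptic and $j(A')=1$. Then $A'$ has at least four connected components, so $\nu(A)=\nu(A')\ge4$, which is impossible. Hence $\nu(A)\le i$. This contradicts Lemma 1.4 if $i=0$, and Proposition 1.2 if $i=1$ and $(*)$ holds. $\square$

## 4. Surfaces with an irrational pencil

We begin the study of $R_4$ with the surfaces for which it can be carried out on a base curve. Let $f:X\to B$ be a fibration with fibers of genus $g$ over a curve of genus $b\ge1$.

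**Theorem 4.1.** *Assume $(*)$ and one of the following:*

(i) *$b\ge2$;*

(ii) *$b=q=1$ and $g=2$;*

(iii) *$b=1$, $g=3$, and $|K|$ is composed with $f$.*

*Then $R_4=VR_3+W^2$.*

Put $\mathcal R_m=f_*\mathcal O_X(mK)$. The bundles $\mathcal R_m\otimes\omega_B^{-m}$ are nef [Ka], and $\deg\mathcal R_1>0$. Set
$$\mathcal P=\mathcal R_3/\mathcal R_1\mathcal R_2,\qquad\mathcal T=\mathcal R_4/\mathcal R_2^2 .$$

We use two results of Butler ([Bu], Theorems 2.1 and 1.2) on bundles over $B$. Here $\mu^-$ denotes the minimal slope.

- If $\mu^-(E)\ge2b$ and $\mu^-(E')>2b$, then $H^0(E)\otimes H^0(E')\to H^0(E\otimes E')$ is onto.
- If $E$ is semistable of slope $\ge2b$, then the kernel of $H^0(E)\otimes\mathcal O_B\to E$ is semistable.

The first of three lemmas is local on $B$; compare [K1].

**Lemma 4.2.** *Under $(*)$, the map $V\otimes\mathcal P\to\mathcal T$ is onto. If $g=2$, then $\mathcal R_1$ is globally generated.*

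*Proof.* Let $F$ be a fiber. For $A\le F$ we have $\hat A^2\le0$, that is, $-2\chi(\mathcal O_A)\le KA$. So $\nu(A)\ge1$ and $\tau(A)\ge0$. By (1.1), $H^1(\mathcal O_F(mK))=0$ for $m\ge2$, so these $\mathcal R_m$ commute with base change.

We claim that $h^1(\mathcal O_{A'}(-K))\le\frac32KA'$ for all $A'\le F$. If $\mathcal O_{A'}(-K)$ has no sections, this is Riemann–Roch. Otherwise, let $A_1$ be defined by the annihilator of a nonzero section. Then
$$h^1(\mathcal O_{A'}(-K))\le h^1(\mathcal O_{A_1})+h^1(\mathcal O_{A'-A_1}(-K)),$$
and the claim follows by induction, since $h^1(\mathcal O_{A_1})\le KA_1$.

Let $U=H^0(\mathcal O_F(2K))$, of dimension $\frac32KF$. The kernel of $U\to U_A$ is $H^0(\omega_{F-A}(K))$. So the claim gives $\dim U_A\ge\frac32KA$.

If the map in the lemma is not onto at $f(F)$, some nonzero functional on $H^0(\mathcal O_F(4K))$ kills $U^2+V\cdot H^0(\mathcal O_F(3K))$. By duality, (2.2) applies; the equation $y'c_y=yc_{y'}$ holds because $H^0(\omega_F(-2K))=0$.

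Here $\gamma$ takes values in $H^0(\mathcal O_F)=\mathbb C$. Either $\gamma=0$, or (2.2.1) shows that $\beta$ has support $F$. In both cases we have a pair. Lemma 2.4(a) gives a pair on a curve $A$ with
$$\tfrac32KA\le p_a(A)+1\le\tfrac12KA+2.$$
Such a curve is a Francia curve, contrary to Lemma 2.4(b).

If $g=2$, then $\mathcal P$ and $\mathcal T$ have ranks 1 and 2. So the surjection $\mathcal R_1\otimes\mathcal P\to\mathcal T$ is an isomorphism modulo torsion. Since $V\otimes\mathcal P$ also surjects, $V$ generates $\mathcal R_1$. $\square$

**Lemma 4.3.** *The map $H^0(\mathcal R_2\otimes\mathcal R_2)\to H^0(\mathcal R_2^2)$ is onto.*

*Proof.* Let $\mathcal N$ be the kernel of $\mathcal R_2\otimes\mathcal R_2\to\mathcal R_4$. It suffices to find a subsheaf of $\mathcal N$ of full rank with vanishing $H^1$.

If $g=2$, use $\det\mathcal R_1\otimes\mathcal R_1^{\otimes2}$, embedded by
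$$(x\wedge y)\otimes v\otimes w\mapsto xv\otimes yw-yv\otimes xw.$$
It has rank 4 and minimal slope greater than $2b-2$.

Let $g\ge3$. Consider the map $x\wedge y\mapsto x\otimes y-y\otimes x$, from the pullback of $\bigwedge^2\mathcal R_1$ to $p_1^*K_S+p_2^*K_S$ on $S\times_BS$. On a general fiber $F\times F$ its zero scheme is the divisor $\Delta+\Delta'$. Here $\Delta$ is the diagonal, and $\Delta'$ is the graph of the hyperelliptic involution, or zero if $F$ is not hyperelliptic.

Choose a resolution $T$ of $S\times_BS$, unchanged over the generic point of $B$, on which the closure of $\Delta'$ is smooth and the image of this map is a line bundle $N$. Let $\rho:T\to B$ be the projection. Then
$$N=p_1^*K_S+p_2^*K_S-\Delta-\Delta'-\Xi,$$
with $\Xi$ effective and vertical. As a quotient of a nef bundle, $N$ is nef.

Both $N$ and $N|_{\Delta'}$ are big on the general fibers. Indeed, the maps they define there send points to the corresponding secant lines, respectively tangent lines, of the canonical image of $F$.

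Let $\mathcal A\subset\mathcal R_1$ be a nonzero ample subbundle. The ample bundle $\mathcal A\otimes\mathcal R_1$ maps nontrivially to $N$. It also maps nontrivially to $N|_{\Delta'}$, by Wronskians. So for each of these two nef bundles, a multiple minus a fiber is effective. Both are therefore big.

Kawamata–Viehweg vanishing on $T$ and on $\Delta'$ gives
$$H^1(K_T+\Delta'+N+\rho^*K_B)=0.$$
Hence the direct image of this bundle on $B$ has vanishing $H^1$. Since $\omega_{S\times_BS}=p_1^*K_S+p_2^*K_S-K_B$, the trace map embeds this direct image in $\mathcal R_2\otimes\mathcal R_2$. Generically it consists of the sections vanishing on $\Delta$. So it is a subsheaf of $\mathcal N$ of full rank. $\square$

**Lemma 4.4.** *Under the hypotheses of Theorem 4.1, $\mu^-(\mathcal R_2)>2b$, unless $b=2$ and $S\to B$ is locally trivial.*

*Proof.* (i) We have $\mu^-(\mathcal R_2)\ge4b-4$, so we may assume $b=2$. If the fibration is not locally trivial, $\omega_{S/B}$ is nef and big ([Be], [X2]). Suppose $\mathcal R_2$ has a quotient $\omega_B^2\otimes\mathcal U^*$ with $\mathcal U$ semistable of degree 0. Then
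$$0\ne H^1(\mathcal R_2\otimes\omega_B^{-1}\otimes\mathcal U)\subset H^1(S,\omega_S\otimes\omega_{S/B}\otimes f^*\mathcal U).$$
The last group vanishes by Kawamata–Viehweg on $\mathbb P(f^*\mathcal U)$, a contradiction.

(ii) The bundle $\mathcal R_1$ is globally generated by Lemma 4.2, and $h^1(\mathcal R_1)=q-b=0$. On an elliptic curve this forces $\mu^-(\mathcal R_1)>1$. The assertion follows because $\mathcal R_1^{\otimes2}\to\mathcal R_2$ is generically onto.

(iii) It suffices to prove $H^1(2K-f^*\mathfrak e)=0$ for every $\mathfrak e$ of degree 2. As $n=p_g\ge4$, we can choose $C=Z+F_1+\dots+F_n$ as in Proposition 1.2 with $F_1+F_2\sim f^*\mathfrak e$. The curve $A=C-F_1-F_2$ is connected and has $j(A)=0$. Hence $h^1(K+A)=h^0(\mathcal O_A)-1$.

If this is nonzero, apply Lemma 1.3 to a nilpotent section. We get $A=A_1+A_2$ with $A_2\ge F_3+F_4$. Since $\nu(A)=\nu(F_1+F_2)=4$, Proposition 1.2 gives $\nu(A_2)=2$. But $KA_2\ge8$ and $K(C-A_2)\ge9$, which contradicts Lemma 1.4(b). $\square$

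(4.5) *Proof of Theorem 4.1.* We first show that $H^0(\mathcal R_2^2)\subset VR_3+W^2$. If $\mu^-(\mathcal R_2)>2b$, this follows from Butler's theorem and Lemma 4.3.

There remains the locally trivial case with $b=2$. The bundles $\mathcal R_m\otimes\omega_B^{-m}$ are then flat with finite monodromy, and $\mathcal R_1\otimes\mathcal R_1\otimes\mathcal R_2\to\mathcal R_2^2$ is a split surjection. So it is enough to treat $H^0(E\otimes E'\otimes\mathcal R_2)$, where $E$ and $E'$ are stable summands of $\mathcal R_1$, both of slope 2.

If $E'\cong\omega_B$, this space is spanned by $H^0(E')\otimes H^0(E\otimes\mathcal R_2)$, by the base-point-free pencil trick.

Otherwise $H^1(E')=0$. The kernel $M$ of $W\otimes\mathcal O_B\to\mathcal R_2$ is semistable of slope $-2$. For $\mathcal G=E'$ or $E\otimes E'$, the cokernel of $H^0(\mathcal G)\otimes W\to H^0(\mathcal G\otimes\mathcal R_2)$ is $H^1(\mathcal G\otimes M)$. It therefore suffices that
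$$H^0(E)\otimes H^1(E'\otimes M)\to H^1(E\otimes E'\otimes M)$$
be onto. Dually, a map $E\to\omega_B\otimes(E'\otimes M)^*$ killing $H^0(E)\ne0$ must vanish. It does, because $E$ is stable and the target is semistable of the same slope.

It remains to show that $V\otimes R_3\to H^0(\mathcal T)$ is onto. The slope bounds give $H^1(\mathcal R_1\otimes\mathcal R_2)=0$, so $R_3\to H^0(\mathcal P)$ is onto. If $g\ge3$, then $\mathcal P$ is a torsion sheaf and Lemma 4.2 finishes the proof.

Let $g=2$. Put $\bar{\mathcal P}=\mathcal P/\text{torsion}$ and $M=\ker(V\otimes\mathcal O_B\to\mathcal R_1)$. By Lemma 4.2 it suffices to prove $H^1(M\otimes\bar{\mathcal P})=0$. The Wronskian $f^*\eta\wedge(x\,dy-y\,dx)$ defines a nonzero map $\omega_B\otimes\det\mathcal R_1\to\bar{\mathcal P}$.

So if this $H^1$ were nonzero, $M^*$ would have a line subbundle of degree at least $\deg\mathcal R_1=\deg M^*$. The quotient would be globally generated of degree $\le0$, hence trivial, and it has rank $p_g-3\ge1$. This contradicts $H^0(M)=0$. $\square$

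## 5. Generators of degree four

We now treat the remaining surfaces by restricting to a canonical curve.

**Theorem 5.1.** *If $(*)$ holds, then $R_4=VR_3+W^2$.*

Assume $(*)$. By Theorem 4.1, we may suppose that $X$ has no fibration of type (i), (ii) or (iii). Suppose that a nonzero functional on $R_4$ kills $VR_3+W^2$, and represent it by a 2-cocycle $\phi$ of $\mathcal O_X(-3K)$. We shall reach a contradiction in (5.4)–(5.6).

Write $y\phi=\delta\alpha_y$ and $s\phi=\delta\alpha_s$, linearly in $y\in V$ and $s\in W$. Define the Massey product
$$\langle s,y\rangle=[s\alpha_y-y\alpha_s]\in H^1(\mathcal O_X),$$
and let $V_0=\{y\in V:\langle W,y\rangle=0\}$. Since $H^1(-K)=0$, we can also write $y\alpha_x-x\alpha_y=\delta c_{xy}$.

**Lemma 5.2.** *If $q=0$ or $q\ge3$, then $V_0=V$. If $q=2$, then $V_0$ has codimension at most 1.*

*Proof.* Fix $s$ and put $t=\langle s,\cdot\rangle$. The class $yt(x)-xt(y)\in H^1(K)$ is represented by $s\,\delta c_{xy}$, so it is zero. Hence
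$$x\,t(y)\wedge t(y')\in H^2(K)$$
is symmetric in $x,y$ and skew in $y,y'$. Such a trilinear form vanishes. By Serre duality, $t(y)\wedge t(y')=0$.

There is no pencil of genus $\ge2$. So by Hodge symmetry and the Castelnuovo–de Franchis theorem, independent classes in $H^1(\mathcal O_X)$ have nonzero product. Thus $t=\lambda\otimes u$, with $\lambda\in V^*=H^2(\mathcal O_X)$ and $u\in H^1(\mathcal O_X)$.

If $t\ne0$, then $xu=0$ for all $x\in\ker\lambda$, so $u\wedge H^1(\mathcal O_X)\subset\mathbb C\lambda$. The left side has dimension $q-1$. Hence $q\le2$. If $q=2$, then $\lambda$ spans the image of $\bigwedge^2H^1(\mathcal O_X)$, so $\ker\lambda$ is independent of $s$. $\square$

(5.3) *Restriction to a canonical curve.* Fix $0\ne x\in V$, with divisor $C$, and let $U=\{s\in W:\langle s,x\rangle=0\}$. The cocycle $\alpha=\alpha_x|_C$ of $\omega_C(-4K)$ represents our functional, viewed on $H^0(\mathcal O_C(4K))$.

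For $s\in U$ write $s\alpha_x-x\alpha_s=\delta c_s$, put $c_y=c_{xy}$, and restrict these cochains to $C$. The expressions $y'c_y-yc_{y'}$ lie in $H^0(\mathcal O_C)=\mathbb C$ and form a Koszul cocycle on $V_C$. They vanish because $\dim V_C\ge3$. So (2.2) provides $\beta$, and $\gamma$ with values in $H=H^0(\mathcal O_C(K))$.

On $X$ we have $\delta(yc_s-sc_y)=x(s\alpha_y-y\alpha_s)$. Therefore, under the inclusion $H/V_C\subset H^1(\mathcal O_X)$,
$$\gamma(s,y)\longmapsto\langle s,y\rangle.\tag{5.3.1}$$

On $Z$ we have $\gamma(s,y)=-sc_y$, and $\dim H_Z\le q$. If $c_y|_Z\ne0$, then $\dim U_\Gamma\le q$ for some component $\Gamma$ of $Z$. By Lemma 1.5,
$$\gamma|_Z=0\quad\text{if }q+\operatorname{codim}_WU\le2.\tag{5.3.2}$$

On an integral component $G$ of $C$ not contained in $Z$, consider the rational function
$$t_s=\gamma(s,y)/y=c_s-s\psi,\qquad\text{where }\psi=c_y/y.$$
It is independent of $y$. Let $L$ be the span of 1 and the $t_s$.

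If $L=\mathbb C$, we may replace $c_s$ by $c_s-t_s$ on $C$. Then $\gamma$ and $\beta$ vanish on $G$, and (5.3.1) and (5.3.2) remain valid. We call this *normalizing at $G$*. To bound $L$ we use Hopf's inequality $\dim LN\ge\dim L+\dim N-1$, valid for nonzero spaces of sections on an integral curve.

(5.4) *The cases $q=0$ and $q\ge3$.* Take $x$ general, and let $G$ be a moving component. By Lemma 5.2 and (5.3.1), $U=W$ and $LV_G\subset V_G$. So $L=\mathbb C$, and we normalize at $G$.

For $0<A\le C-G$, Lemma 1.4(c) and Proposition 1.2 give $\dim W_A\ge h^0(\omega_A)+3$. Lemma 2.1 then yields $\beta=0$, contrary to (2.2).

(5.5) *The case where $q=1$ and $|K|$ is composed with a pencil.* Take $x$ general, so that $C=Z+F_1+\dots+F_n$. Here $U$ has codimension at most 1.

We claim that $L=\mathbb C$ on some $F_i$. If the pencil is elliptic, then $\dim H\le n$. So $H$ is the sum of the lines $H^0(\omega_{F_i}(-K))$, and $\dim H_{F_1}=1$.

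If the pencil is rational, choose $y$ vanishing on $F_2$ but not on $F_1$. Suppose some $t_s$ is nonconstant on $F_1$. Then $\gamma(s,y)$ spans $H/V_C$ and vanishes on $F_2$, so $\dim H_{F_2}=1$. This proves the claim.

Normalize at such a component $G$. Let $0<A\le C-G$ and $A'=C-A$. If $j(A')=1$, then $G$ is a connected component of $A'$. Its genus $g$ is at least 4, since (ii) and (iii) are excluded, so $\tau(A')\ge g-2\ge2$. In all cases, Proposition 1.2 gives
$$\dim U_A\ge h^0(\omega_A)+\tau(A)+\tau(A')-j(A')\ge h^0(\omega_A)+2.$$
Hence $\beta=0$ by Lemma 2.1.

Consequently $u=c_s/s$, for general $s\in U$, is a cochain of meromorphic sections independent of $s$. It satisfies $\delta u=\alpha$ and $\gamma(s,y)=s(yu-c_y)$ for all $s\in U$.

The section $yu-c_y$ vanishes along $Z$ by (5.3.2). It vanishes along each $F_i$, because $\dim H_{F_i}\le2$ while $\dim U_{F_i}\ge KF_i\ge4$ by Lemma 1.4(c). So both $Vu$ and $Uu$ are regular.

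By $(*)$, the common zero scheme of $V$ and $U$ is empty or a single reduced point $p$. In the first case $\alpha$ is a coboundary. In the second, $\mathfrak m_p$ kills the polar part of $u$, so our functional is a multiple of evaluation at $p$. It cannot then kill $W^2$, which has no base points. Both cases are contradictory.

(5.6) *The remaining cases.* Now either $q=2$, or $q=1$ and $|K|$ is not composed with a pencil.

In both cases $K^2\ge10$. If $q=2$, the Albanese image is a surface, so $K^2\ge4\chi\ge12$ by [P]. If $q=1$, the Albanese fibers have genus at least 3, so $K^2\ge\frac83\chi>10$ by the slope inequality [X2].

*Step 1. The codimension $e$ of $V_0$ satisfies $e+q\le3$.*

By Lemma 5.2 we may assume $q=1$. For general $x$ we have $C=Z+G$. Since $LV_G\subset H_G$, Hopf's inequality gives $\dim L\le2$. So the $s\in U$ with $t_s$ constant form a subspace of codimension at most 2 in $W$.

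For such $s$, the section $\gamma(s,y)-t_sy$ vanishes on $G$, and on $Z$ by (5.3.2). Hence $\langle s,V\rangle=0$ by (5.3.1). The bilinear form $\langle\ ,\ \rangle$ therefore has rank at most 2.

In particular $\dim V_0\ge2$. From now on $x$ is general in $V_0$, so that $U=W$. Let $Z_0\ge Z$ be the fixed part of $|V_0|$.

*Step 2. On every moving component $G$ of $C$ we have $L=\mathbb C$.*

We have $\dim L\le2$. This follows from $LV_G\subset H_G$ if $q=1$, and from $L(V_0)_G\subset V_G$ if $q=2$.

Let $\xi\subset G$ be the finite scheme defined by the annihilator of the polar part of $\psi$. Since $V\psi$ is regular, $\xi\subset Y$. The function $t_s$ is constant exactly when $s$ vanishes on $\xi$, so $\dim W_\xi\le1$. By $(*)$, $\xi$ is empty or a reduced point $p$.

In the latter case some nonconstant $t_s$ satisfies $\mathfrak m_pt_s\subset\mathcal O_G$. If $p$ is a smooth point, then $t_s$ has degree 1 and $G$ is rational. If $p$ is singular, then $\mathfrak m_pt_s\subset\mathfrak m_p$, so $t_s$ is integral and hence constant. Both are impossible.

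Normalize at one such $G$. Let $A$ be the support of $\beta$, and put $A'=C-A\ge G$.

*Step 3. $(\beta,\gamma)$ is a pair on $A$.*

We must show that the sections $\kappa_y$ of (2.2.2) vanish. For $s=y'^2$, the cochain $c_s-y'c_{y'}$ is a constant $\lambda$, and $\gamma(s,y)=\lambda y$. The normalization gives $\lambda=0$. Thus $y'^2\kappa_y=0$ for all $y'\in V$.

Suppose then that $\kappa_y\ne0$ at the generic point of a component $\Gamma$, which must lie in $Z$. The image of $\gamma(W,y)$ in the stalk of $\mathcal O_{A'}(K)$ at that point has dimension at least $\dim W_\Gamma\ge3$. On the other hand, $V_0$ maps to zero there, and $\dim H/(V_0)_C\le e+q\le3$. It follows that
$$\dim W_\Gamma=3,\qquad \dim H/(V_0)_C=e+q=3,\qquad H=(V_0)_C+\gamma(W,y),\tag{5.6.1}$$
and that $H/(V_0)_C$ injects into the stalk. In particular $e\ge1$ and $V_G=(V_0)_G$.

Suppose $|V_0|$ is not composed with a pencil, so that $C=Z_0+G$. Some $y'\notin V_0$ vanishes on $G$, and the function $y'/x$ shows that $h^0(Z_0)\ge2$. A nonconstant $\zeta\in H^0(\mathcal O_X(Z_0))$ satisfies $\zeta V_0\subset V$. So $\zeta$ preserves $(V_0)_G$ and is constant on the general $G$. This is impossible.

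Hence $|V_0|$ is composed with a pencil $|F|$, and so is $|K|$. We must then have $q=2$ and $e=1$. The pencil is rational, and $n=p_g-1=\chi\ge3$.

Sections outside $V_0$ are nonzero in the stalk above, so $C$ exceeds $Z$ along $\Gamma$. Therefore
$$C=Z+F_0+F_1+\dots+F_{n-1},$$
where $F_0\ge\Gamma$ is a fixed member of the pencil.

For $y'\in V_0$ we have $\gamma(W,y')\subset V_C\neq H$, so (5.6.1) fails for $y'$ and $\kappa_{y'}=0$. We may thus assume that $y$ has divisor $Z+F'+F_1+\dots+F_{n-1}$, with $F'$ general.

By (2.2.1) and (5.3.2), every $\gamma(s,y)$ vanishes on $C-F_0$. So it is a section of $\omega_{F_0}(-K)=\mathcal O_X(F_0)/\mathcal O_X$, a sheaf generated by $y$ at the generic point of $\Gamma$. In the stalk above, $y=s_0\kappa_y\ne0$ for some $s_0$, and every $s\kappa_y$ is a multiple of $y$. Hence $s_0$ is a unit there, and $\gamma(s,y)/y=s/s_0$ on $\Gamma$.

Thus $\mathcal O_X(F_0)|_\Gamma$, modulo torsion, has three independent sections. It follows that $F\Gamma\ge2$, with rational intersection numbers on $X$.

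By Lemma 1.5, $\Gamma\cong\mathbb P^1$ and $K\Gamma=1$, so $\Gamma^2\ge-3$. If $z$ is the multiplicity of $\Gamma$ in $Z$, then
$$1=nF\Gamma+Z\Gamma\ge6-3z,$$
so $z\ge2$. Since $F$ is nef, $F^2=FF_0\ge2$ and $KF=nF^2+ZF\ge10$. Hence $K^2\ge10n>9\chi$, contradicting the Miyaoka–Yau inequality. This completes Step 3.

*Step 4. Conclusion.*

By Lemmas 2.4(a) and 1.4(c), after shrinking $A$ and setting again $A'=C-A$, we have
$$h^0(\mathcal O_A)=1,\qquad\tau(A)+\tau(A')\le j(A')\le1 .$$

If $j(A')=0$, then $\nu(A)=1$. By Lemma 2.4(b), $A$ is not a Francia curve. So $KA'\le2$ by Lemma 1.4(b). The index theorem then shows that $A'=G$ belongs to a pencil of curves of genus 2.

If $j(A')=1$, then $G$ is a fiber of an elliptic pencil and a connected component of $A'$. From $\tau(A)=\tau(A')+h^0(\mathcal O_{A'})-1$ we get $\tau(A')=0$ and $h^0(\mathcal O_{A'})\le2$. Again $G$ has genus 2.

In both cases $|V_0|$ is composed with a genus 2 fibration $f:S\to B$, and $A'$ contains at most two moving components.

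If $B=\mathbb P^1$, then $h^1(f_*\omega_S)=q>0$, so one summand of $f_*\omega_S$ has no sections. Then $|K|$ is composed with $f$, contrary to Proposition 1.2. So $B$ is elliptic, and $q=2$ because (ii) is excluded. As $|K|$ is not composed with $f$, we have $V_0=H^0(B,\mathfrak d)$ with $\deg\mathfrak d=n=p_g-1\ge3$.

Fix $s$. By Step 2, $t_s$ takes constant values $\lambda_1=0,\lambda_2,\dots,\lambda_n$ on the moving components $G=F_1,\dots,F_n$. For $y\in V_0$, the section $\gamma(s,y)$ lies in $V_C$ and vanishes on $G$. It therefore comes from $V_0$, since $V_G\ne(V_0)_G$ and $e=1$.

So the diagonal matrix $(\lambda_i)$ preserves the space of values of $H^0(\mathfrak d)$ at the points $f(F_i)$. By the residue theorem, this space is a hyperplane whose equation has all coefficients nonzero. Hence all $\lambda_i$ are zero. Thus $A'$ contains all $n\ge3$ moving components, a contradiction. Theorem 5.1 is proved. $\square$

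(5.7) *Proof of Theorem 0.1.* By Theorem 3.1, $R$ is generated as a $P$-module by 1 and by elements $v_i$ of degrees 3 and 4. Its relations as an algebra are generated by the module relations, of degrees $\le7$, and by those expressing $v_iv_j$ in terms of the module generators, of degrees $\le8$.

Under $(*)$, all $v_i$ have degree 3 by Theorem 5.1, and the module relations have degrees $\le6$. So (3) implies (2), which implies (1).

If (1) holds, then $(R_4)_Y=(W_Y)^2$. Since $R_4$ embeds $Y$, so does $W$. $\square$

(5.8) *Proof of Corollary 0.2.* A $(-2)$-curve $A$ lies in some canonical curve and has $A(K_S-A)=2$. So there is none, and $S=X$. A Francia curve has $h^0(\mathcal O_A(K))\le2$, by Riemann–Roch and (1.1). It too would lie in a canonical curve, with $A(K-A)=2$. So there are no Francia curves.

If $K^2\ge10$, Reider's theorem [Rd] now shows that $2K$ is very ample, and $(*)$ holds.

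Let $K^2\le9$. There is no pencil of curves of genus 2, so the inequality $K^2\ge8(g-1)(b-1)$ of [Be] excludes pencils with $b\ge2$. The two inequalities quoted at the start of (5.6) exclude $q=1$ and $q=2$.

We are therefore in the situation of (5.4). That argument uses $(*)$ only through the inequality $\nu(A)\ge2$, which is now our hypothesis. Hence $R_4=VR_3+W^2$, and Theorem 0.1 applies. $\square$

We end by showing that the hypotheses cannot be relaxed.

**Example 5.9.** Let $(B,o)$ be an elliptic curve and let $\Sigma=\mathbb P(\mathcal O(3o)\oplus\mathcal O(o))$. Let $H$ be the tautological class, $F_o$ the fiber over $o$, and $\Gamma\sim H-3F_o$ the negative section. Let $S$ be the double cover of $\Sigma$ given by $3H-4F_o$, branched along $\Gamma$ and a general member of $|5(H-F_o)|$. These two curves are smooth and disjoint.

Then $K_S$ is the pullback of $H$, and $p_g=4$, $q=1$, $K^2=8$. Both $R_1$ and $R_2$ are pulled back from $\Sigma$. The base scheme of $|H|$ is the point $\Gamma\cap F_o$, so $Y$ has length 2 and is contracted by $|2K|$. Thus $R$ has a generator of degree 4.

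Yet the general canonical curve is smooth and bielliptic of genus 9, hence 3-connected and not hyperelliptic. So the theorem of [Fr] does not extend as stated to irregular surfaces.

**Remark 5.10.** The very general double plane branched along an octic has $p_g=3$ and $Y=\emptyset$, and all its canonical curves are integral. Its canonical ring has a generator of degree 4. So the equivalence in Theorem 0.1 and Corollary 0.2 both fail for $p_g=3$.
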